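\documentclass[reqno]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rr}{\rightrightarrows}

\title{Augmentations and non-decomposable Lagrangian fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we show that an exact Lagrangian filling of a Legendrian knot need not be decomposable. The Legendrian link of every plane curve singularity other than those of type $ADE$, $X_9$ and $J_{10}$ has infinitely many non-decomposable fillings. This includes the $(3,7)$ and $(4,5)$ torus knots. The obstruction comes from the augmentation induced by a filling, with coefficients in its fundamental groupoid.
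\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Augmentations are the most accessible part of the Chekanov--Eliashberg differential graded algebra (DGA) of a Legendrian knot \cite{Che}. Henry and Rutherford \cite{HR} showed that the augmentation variety is a disjoint union of simple pieces, indexed by the normal rulings of a front. Su \cite{Su} and An, Bae and Su \cite{ABS} extended this to Legendrian tangles and graphs, by cutting the front into slices with one crossing, cusp or vertex each. In this sense, every augmentation is assembled from elementary pieces.

The geometric source of augmentations is the theory of exact Lagrangian fillings \cite{EHK}. It has elementary pieces of its own: births of unknots, saddles, and traces of Legendrian isotopies. A filling or cobordism built from these is called \emph{decomposable}, and such a construction of a filling determines a normal ruling; see \cite{CNS}. It is natural to ask whether all fillings arise in this way. The question goes back to Chantraine \cite{Cha} and to Ekholm, Honda and K\'alm\'an \cite{EHK}, and is surveyed in \cite{BLL}.

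For cobordisms with a non-empty negative end, the answer is no. There are Lagrangian caps \cite{Sau,Lin}, and there are recent non-decomposable cobordisms between knots \cite{DR,DRG,GK}. These examples are detected in smooth topology, because their height functions must have local maxima. To our knowledge, no non-decomposable \emph{filling} was known. In particular, the infinite families produced by Legendrian loops \cite{CG1,CN,GSW} are decomposable by construction.

In this article, we answer the question for fillings. For a positive braid word $\beta$, let $\Lambda_\beta$ be its Legendrian rainbow closure. Let $\Lambda_0$ be the two-component link obtained in this way from
\[
\beta_0=\sigma_1^3\sigma_2^2\sigma_1^2\sigma_2^2.
\]

\begin{maintheorem}[Theorem~\ref{thm:main}, Corollary~\ref{cor:singularities}]
Each of the following Legendrian links has infinitely many embedded, orientable, exact Lagrangian fillings which are pairwise not Hamiltonian isotopic, and none of which is Hamiltonian isotopic to a decomposable filling:
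\begin{enumerate}
\item the link $\Lambda_0$, and the positive end of any orientable decomposable cobordism from $\Lambda_0$;
\item the $(p,q)$ torus link $\Lambda_{(\sigma_1\cdots\sigma_{p-1})^q}$, for all $p,q\ge3$ with $(p-2)(q-2)>4$;
\item the Legendrian link of any isolated plane curve singularity which is not of type $ADE$, $X_9$ or $J_{10}$.
\end{enumerate}
Moreover, these fillings of $\Lambda_0$ remain non-decomposable after concatenation with any orientable exact cobordism all of whose components reach the positive end.
\end{maintheorem}

The fillings of $\Lambda_0$ are not new. They are among those constructed by Casals and Gao \cite{CG2} through iterated Lagrangian disk surgery \cite{Yau,STW}. Disk surgery preserves the smooth isotopy class, so a symplectic obstruction is needed. Our contribution is such an obstruction, Theorem~\ref{thm:obstruction}.

The idea is as follows. A filling $L$ sends each Reeb chord to a sum of paths in $L$, namely the boundaries of rigid holomorphic disks. At a saddle, one chord is sent to a \emph{single} path, and the DGA below the saddle is obtained by inverting that chord. Now suppose that a curve $\gamma\subset L$ bounds a Lagrangian disk in the complement of $L$. The disk co-orients $\gamma$, and we show that each backward crossing of $\gamma$ must come with a factor $1+\gamma$. So a single path can cross $\gamma$ only forwards. Suppose finally that there are three such curves, and that
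\[
2[\gamma_1]+3[\gamma_2]+11[\gamma_3]
\]
is the class of a boundary component of $L$. An arc has intersection number at most one with a boundary component. Hence an arc which crosses the $\gamma_i$ only forwards does not cross them at all, and no sequence of saddles can cut $L$ into disks.

Several ingredients have precedents. The effect of a saddle on augmentations was computed in \cite{EHK}, and was used to produce cluster charts in \cite{GSW}. The factor $1+\gamma$ is a non-commutative form of the wall-crossing formula \cite{STW,PT} and of the upper bounds of cluster theory \cite{BFZ}. The coefficients $2,3,11$ are degrees of cluster variables in the sense of \cite{Gra}.

The links in (2) and (3) also have decomposable fillings. We do not decide whether every fillable link has a decomposable filling, whether every Lagrangian disk filling is decomposable, or what happens for the excluded singularities.

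\subsection*{Organization}
In Section~\ref{sec:prelim}, we recall fillings and compressing disks, and show that a compressing disk factors a filling through the Hopf link. In Section~\ref{sec:dga}, we recall the DGA with path coefficients and study its behavior under elementary cobordisms. In Section~\ref{sec:aug}, we prove the obstruction. In Section~\ref{sec:fillings}, we find fillings to which it applies and prove the Main Theorem.

\section{Preliminaries}\label{sec:prelim}

\subsection{Exact Lagrangian fillings}
Let $\lambda=\frac12\sum_j(p_jdq_j-q_jdp_j)$ and $\omega=d\lambda$ on $\RR^4$, and fix a closed ray $\ell$ starting at the origin. Then $(\RR^4\setminus\ell,\lambda)$ is the symplectization of $S^3$ minus a point, that is, of the standard contact $\RR^3$.

\begin{definition}[Cobordisms and fillings]
A \emph{cobordism} from $\Lambda_-$ to $\Lambda_+$ is an oriented embedded Lagrangian surface in $\RR^4\setminus\ell$ which, outside a compact set, consists of a negative cone over $\Lambda_-$ and a positive cone over $\Lambda_+$. We require that $\lambda$ has a primitive on it which is constant on each of these two ends. A \emph{filling} of $\Lambda$ is defined in the same way, with $\Lambda_-=\varnothing$ and $\Lambda_+=\Lambda$, except that it may meet $\ell$.
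\end{definition}

We regard cobordisms as compact surfaces with boundary, and write $E\cup C$ for the concatenation with $E$ below $C$. Two fillings of $\Lambda$ are \emph{isotopic} if they are connected through fillings of $\Lambda$. Equivalently, they differ by a compactly supported Hamiltonian isotopy.

\begin{remark}\label{rem:conventions}
Some authors only require the primitive to be locally constant on the end of a filling. The constants can be made equal by an exact deformation arbitrarily far out on the end, so this makes no difference below.

The ray $\ell$ makes no difference either. A small Hamiltonian perturbation moves a filling off $\ell$. Let $L_s$ be an isotopy such that $L_0$ and $L_1$ miss $\ell$. All $L_s$ miss some subray $\ell'$. By cutting off the cotangent lift of a flow along the line containing $\ell$, we obtain a Hamiltonian diffeomorphism $\psi$, compactly supported away from $L_0\cup L_1$, with $\psi(\ell')=\ell$. Then $\psi(L_s)$ is an isotopy from $L_0$ to $L_1$ which misses $\ell$.
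\end{remark}

\begin{definition}[Decomposable cobordisms {\cite{Cha,EHK}}]
An \emph{elementary cobordism} is one of the following:
\begin{itemize}
\item the \emph{trace} of a Legendrian isotopy;
\item the \emph{birth} of a split standard unknot;
\item a \emph{saddle}, whose negative end is obtained from its positive end by resolving a contractible Reeb chord (a pinch move).
\end{itemize}
A cobordism or filling is \emph{decomposable} if it is isotopic to a concatenation of elementary cobordisms.
\end{definition}

Note that every component of a decomposable cobordism reaches its positive end.

\subsection{Compressing disks}

\begin{definition}[Compressing disks]\label{def:disk}
A \emph{compressing disk} for a filling $L$ is an embedded Lagrangian disk $D\subset\RR^4$ such that $\gamma=\partial D$ equals $D\cap L$, and $TD\cap TL=T\gamma$ along $\gamma$.

Let $n$ be a vector field along $\gamma$ pointing into $D$. The form $\omega(n,\cdot)|_{TL}$ has kernel $T\gamma$, so it co-orients $\gamma$ in $L$. We orient $\gamma$ so that a path $\eta$ crossing it once in the positive direction has $\eta\cdot\gamma=1$.
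\end{definition}

Let $H$ be the Legendrian Hopf link formed by the standard unknot and a small Reeb push-off of it.

\begin{proposition}\label{prop:hopf}
There is an annulus $L_H$ filling $H$, with a co-oriented core curve $\gamma_H$, which has the following property. If $D$ is a compressing disk for a filling $L$ of $\Lambda$, then $L$ is isotopic to $L_H\cup E$ for some cobordism $E$ from $H$ to $\Lambda$. The isotopy takes $\partial D$ to $\gamma_H$ as co-oriented curves.
\end{proposition}

\begin{proof}
We first build the model. In $T^*\RR^2=\RR^4$, let $D_0$ be the unit disk in the zero section and let $N$ be the conormal bundle of the unit circle. Choose a smooth function $\rho$ with $\rho=0$ on $[0,1]$ and $0<\rho'\le\frac12$ on $(1,\infty)$. Put $v(q)=\rho(|q|)q/|q|$ and
\[
\lambda_v=p\,dq-d\langle p,v(q)\rangle .
\]
The Liouville field of $\lambda_v$ is $Z=v(q)\,\partial_q+(1-Dv)p\,\partial_p$, where $Dv$ is symmetric with eigenvalues in $[0,\frac12]$. So $Z$ is complete and tangent to $N$, and its backward flow carries every compact set into every neighborhood of $D_0$.

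The Liouville fields of all convex combinations of $\lambda_v$ and $\lambda$ are complete and transverse to the spheres of radius at least $2$. By \cite[Proposition~11.8]{CE}, there is a diffeomorphism $\Theta$ of $\RR^4$ such that $\Theta^*\lambda-\lambda_v$ is the differential of a compactly supported function. Let $L_H=\Theta(N)$, and let $\gamma_H$ be the boundary of its compressing disk $\Theta(D_0)$.

In the coordinates $q+ip$, the annulus $N$ meets the sphere of radius $2$ in the two circles $2e^{\pm i\pi/3}S^1$, where $S^1\subset\RR^2$ is the unit circle. They are Legendrian for all the forms above. By Gray stability, $L_H$ fills a link isotopic to this pair of circles in the standard sphere. The circle $e^{i\theta}S^1$ is a Reeb push-off of $S^1$, and is disjoint from $S^1$ for $0<\theta<\pi$. So the link is isotopic to $H$. After composing $\Theta$ with a Hamiltonian isotopy which lifts a contact isotopy near infinity, we may assume that $L_H$ fills $H$ and misses $\ell$.

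Now let $L$ and $D$ be given. Extend $D$ to a slightly larger open Lagrangian disk, which meets $L$ cleanly along $\partial D$. By the neighborhood theorem for clean intersections \cite{Poz} (see also \cite{Yau,PT}), there are a compact convex neighborhood $U$ of $D_0$ and a symplectic embedding $\psi\colon U\to\RR^4$ with $\psi(D_0)=D$ and $\psi^{-1}(L)=N\cap U$. By the Alexander trick, two symplectic embeddings of $U$ into $\RR^4$ differ by a compactly supported Hamiltonian diffeomorphism. After an isotopy of $L$, we may therefore assume that $\psi=\Theta|_U$.

Let $\phi^s$ be the flow of $\Theta_*Z$. It rescales $\omega$ by positive constants, preserves $L_H$, fixes $\Theta(D_0)$, and is radial outside a compact set. Thus $\phi^s(L)$ is an isotopy of fillings of $\Lambda$, and $\phi^s(L)$ agrees with $L_H$ on $\phi^s(\Theta(U))$. For large $s$, this set contains any given ball. Then $\phi^s(L)=L_H\cup E$, and the primitive of $\lambda$ is constant on the negative end of $E$ because it is constant on the end of $L_H$. Finally, we perturb the compact part of $E$ off $\ell$.
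\end{proof}

\subsection{Fillings of positive braid closures}\label{sec:braids}
The front of the rainbow closure $\Lambda_\beta$ is obtained by closing up the positive braid word $\beta$ with nested arcs. Braid relations, cyclic rotations and positive Markov stabilizations of $\beta$ are realized by Legendrian isotopies. If $\beta'$ is obtained from $\beta$ by deleting letters, then there is a decomposable cobordism from $\Lambda_{\beta'}$ to $\Lambda_\beta$. See \cite{CN,GSW} for these facts.

A \emph{brick} of $\beta$ is a pair of consecutive occurrences of the same letter. Two bricks are joined by an edge if they share an occurrence, or if their letters are $\sigma_i$ and $\sigma_{i+1}$ and their positions interlace. The \emph{brick quiver} of $\beta$ is an orientation of this graph.

We identify a quiver with its skew-symmetric matrix $(b_{ij})$, where $b_{ij}>0$ is the number of arrows $i\to j$. The \emph{mutation} $\mu_k$ adds an arrow $i\to j$ for each path $i\to k\to j$, reverses the arrows at $k$, and cancels $2$-cycles.

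\begin{theorem}[Casals--Gao {\cite[Theorem~1.1]{CG2}}]\label{thm:CG}
Suppose that $\beta$ contains every generator of the braid group, and let $Q=(b_{ij})$ be obtained from its brick quiver by any sequence of mutations. Then $\Lambda_\beta$ has a connected filling $L$ with compressing disks $D_i$, one for each vertex of $Q$, such that the curves $\gamma_i=\partial D_i$ form a basis of $H_1(L;\ZZ)$ and $\gamma_i\cdot\gamma_j=b_{ij}$, up to an overall sign.
\end{theorem}

Here the curves are oriented by their disks. It is for these orientations that disk surgery induces the mutation of curve configurations of \cite{STW}. Casals and Gao prove that the surgeries can be iterated indefinitely.

\section{DGA invariants with path coefficients}\label{sec:dga}

\subsection{Chekanov--Eliashberg DGAs and cobordisms}
Let $\FF=\ZZ/2\ZZ$. Fix a Legendrian link $\Lambda$ and a set $P\subset\Lambda$ with one point on each component. Let $C$ be a cobordism from a generic link $\Lambda'$ to $\Lambda$. We regard each Reeb chord of $\Lambda'$ as an arrow from its upper to its lower endpoint.

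\begin{definition}[DGAs with path coefficients]
The algebra $\cA(\Lambda';C)$ has an $\FF$-basis consisting of the composable words
\[
g_0a_1g_1\cdots a_mg_m,\qquad m\ge0,
\]
which begin and end in $P$. Here the $a_j$ are Reeb chords of $\Lambda'$ and the $g_j$ are homotopy classes of paths in $C$. The product of two words is their concatenation if this is defined, and is zero otherwise.

The differential $\partial$ vanishes on paths. On a chord it counts the usual rigid disks, recording both the negative punctures and the boundary arcs between them. The orientation of $\Lambda'$ gives a $\ZZ/2\ZZ$-grading, in which paths are even.
\end{definition}

When $C$ is trivial, we write $\cA(\Lambda)$. For a filling $L$ of $\Lambda$, we have
\[
\cA(\varnothing;L)=\FF[\pi_L],
\]
where $\pi_L=\pi_1(L,P)$ is the groupoid of homotopy classes of paths in $L$ with endpoints in $P$.

Two DGA morphisms $f,g$ with source $\cA(\Lambda';C)$ are \emph{homotopic}, written $f\simeq g$, if there is an odd linear map $K$ which vanishes on paths and satisfies
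\[
K(xy)=K(x)g(y)+f(x)K(y),\qquad f+g=\partial K+K\partial .
\]
This is an equivalence relation, since $\partial$ decreases the length of chords; see \cite[Chapter~26]{FHT}. Homotopic morphisms to $\FF[\pi_L]$ agree on all cycles.

\begin{theorem}[Functoriality {\cite[Sections~3 and~6]{EHK}}]\label{thm:EHK}
Let $E$ be a cobordism from $\Lambda_-$ to $\Lambda_+$, and let $C$ be a cobordism from $\Lambda_+$ to $\Lambda$. Counting rigid holomorphic disks on $E$ defines a DGA morphism
\[
\Phi_E\colon\cA(\Lambda_+;C)\longrightarrow\cA(\Lambda_-;E\cup C),
\]
which on paths is induced by inclusion. It has the following properties.
\begin{enumerate}
\item The homotopy class of $\Phi_E$ is independent of choices and invariant under isotopies of $E$, where paths are identified along the isotopy. Moreover, $\Phi_{E'\cup E}\simeq\Phi_{E'}\Phi_E$.
\item If $E$ is a trace, then $\Phi_E$ is a homotopy equivalence.
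\item If $E$ is a birth, then $\Phi_E$ fixes the chords of $\Lambda_-$.
\item After composing with traces, we may assume that a saddle $E$ at a chord $c$ has the following form. The chords of $\Lambda_-$ are the chords $a\ne c$ of $\Lambda_+$, and
\[
\Phi_E(c)=\eta,\qquad \Phi_E(a)=a+(\text{words in paths and in chords shorter than }a).
\]
Here $\eta$ is the arc through the saddle which joins the two ends of $c$, so that $E$ retracts onto $\Lambda_+\cup\eta$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{EHK}, the boundary of a disk is recorded in homology. The homotopy classes of the boundary arcs are also constant in families and concatenate under breaking, so the same proofs apply to path coefficients. This refinement is standard; see \cite{CDGG,EL}.

For (4), see \cite[Section~6.5]{EHK} and \cite{CN}. One first makes $c$ simple, in the sense of \cite{EHK}, by an isotopy away from $c$. The correction terms then count disks with positive corners at $a$ and at $c$. Their negative corners are shorter than $a$, because $c$ can be made arbitrarily short.
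\end{remark}

For a filling $L$ of $\Lambda$, we call $\epsilon_L=\Phi_L\colon\cA(\Lambda)\to\FF[\pi_L]$ the \emph{augmentation} of $L$.

\subsection{Descent along elementary cobordisms}
Let $E$ be an elementary cobordism as in Theorem~\ref{thm:EHK}, and assume that every component of $C$ meets $\Lambda$. Write $\Phi\colon\cA_+\to\cA_-$ for $\Phi_E$. If $E$ is a saddle, we join the ends of $c$ to $P$ by paths in $C$. We can then regard $c$ and $\eta$ as elements of $\cA_+$ and $\cA_-$.

\begin{lemma}\label{lem:descent}
Let $L$ be a filling of $\Lambda$, and let $f,f'\colon\cA_-\to\FF[\pi_L]$ be DGA morphisms.
\begin{enumerate}
\item Suppose that $f\Phi$ is homotopic to a morphism with values in a subalgebra $\cU$. If $E$ is a saddle, then $f(\eta)\in\cU$. If in addition $f(\eta^{-1})\in\cU$, or if $E$ is a trace or a birth, then $f$ is homotopic to a morphism with values in $\cU$.
\item If $f\Phi\simeq f'\Phi$, then $f\simeq f'$.
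\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a homotopy from $f\Phi$ to $g$, where $g$ has values in $\cU$ in case (1) and $g=f'\Phi$ in case (2).

Suppose that $E$ is a trace, and let $\Psi$ be a homotopy inverse of $\Phi$. Then $f\simeq f\Phi\Psi\simeq g\Psi$, which gives both statements.

Suppose that $E$ is a birth. Let $\cA'\subset\cA_+$ be the sub-DGA generated by the paths and the chords of $\Lambda_-$. Then $\Phi$ identifies $\cA_-$ with the quotient of $\cA'$ in which the loop around the new unknot is made trivial. This is a relation among paths, and on paths we have $g=f\Phi$ and $K=0$. So $g$ and $K$ descend to $\cA_-$, which gives both statements.

Suppose that $E$ is a saddle. The groupoid $\pi_1(E\cup C,P)$ is obtained from $\pi_1(C,P)$ by freely adjoining the invertible arrow $\eta$. By Theorem~\ref{thm:EHK}(4) and induction on the length of chords, $\Phi$ extends to an isomorphism
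\[
\cA_+[c^{-1}]\cong\cA_- .
\]
In particular, $\Phi$ is injective, so $c$ is an even cycle. Hence $f(\eta)=g(c)$. We also have $K(c)=0$, since $\FF[\pi_L]$ has no non-zero odd elements. We extend $g$ and $K$ to $\cA_-$ by
\[
g(c^{-1})=f(\eta^{-1}),\qquad K(c^{-1})=0 .
\]
The identities $g\partial=0$ and $f+g=K\partial$ hold on generators, so they hold everywhere. In case (1), the extension of $g$ has values in $\cU$ provided that $f(\eta^{-1})\in\cU$. In case (2), it equals $f'$.
\end{proof}

\section{Augmentations}\label{sec:aug}

\subsection{The subalgebra of a co-oriented curve}\label{sec:curve}
Let $\gamma$ be a co-oriented simple closed curve in the interior of a filling $L$, and assume that it is not null-homotopic. Its lifts $\tilde\gamma$ to the universal cover of its component of $L$ are disjoint lines, whose dual graph is a tree.

Call a path transverse to $\gamma$ \emph{reduced} if its lift meets each of these lines at most once. A path which is not reduced backtracks in the tree, so it has two consecutive crossings whose lifts lie on the same line. These crossings have opposite signs, and the subpath between them is homotopic into $\gamma$. Pushing this subpath across $\gamma$ removes both. So every class in $\pi_L$ has a reduced representative.

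\begin{definition}
A class $\eta\in\pi_L$ with lift $\tilde\eta$ is \emph{non-negative} for $\gamma$ if $\tilde\eta\cdot\tilde\gamma\ge0$ for every lift $\tilde\gamma$. It is \emph{neutral} for $\gamma$ if all these numbers vanish.

Let $\alpha$ be a path transverse to $\gamma$ with endpoints in $P$. For a set $J$ of negative crossings of $\alpha$, let $\alpha_J$ be obtained by inserting one turn around $\gamma$ at each crossing in $J$. We put
\[
\langle\alpha\rangle=\sum_J[\alpha_J]\in\FF[\pi_L],
\]
and define $\cU_\gamma$ to be the span of all $\langle\alpha\rangle$.
\end{definition}

In other words, each negative crossing carries a factor $1+\gamma$. Since $\langle\alpha\alpha'\rangle=\langle\alpha\rangle\langle\alpha'\rangle$, the subspace $\cU_\gamma$ is a subalgebra.

\begin{lemma}\label{lem:paths}
\leavevmode
\begin{enumerate}
\item A class $\eta\in\pi_L$ lies in $\cU_\gamma$ if and only if it is non-negative for $\gamma$.
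\item Let $\bar f\in\FF[H_1(L,P)]$ be the image of an element of $\cU_\gamma$, and let $m>0$. The sum of the terms $\xi$ of $\bar f$ with $\xi\cdot\gamma=-m$ is divisible by $(1+[\gamma])^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha\cdot\gamma=-m$, then $\alpha$ has at least $m$ negative crossings. This gives (2). If $\eta$ is non-negative, a reduced representative $\alpha$ has no negative crossings, so $\eta=\langle\alpha\rangle\in\cU_\gamma$.

For the converse, we first show that $\cU_\gamma$ is spanned by the elements $\langle\alpha\rangle$ with $\alpha$ reduced. If $\alpha$ is not reduced, choose two consecutive crossings as above. Exactly one of them is negative. Push the subpath between them across $\gamma$, once with and once without the inserted turn. This gives $\langle\alpha\rangle=\langle\alpha'\rangle+\langle\alpha''\rangle$, where $\alpha'$ and $\alpha''$ have two fewer crossings, and we conclude by induction.

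Now suppose that a lift $\tilde\eta$, starting at a point $\tilde p$ over $p\in P$, satisfies $\tilde\eta\cdot\tilde\gamma=-1$. Define a linear map $\chi\colon\FF[\pi_L]\to\FF$ as follows. It is $1$ on the classes which start at $p$ and whose lift from $\tilde p$ ends on the other side of $\tilde\gamma$, and it is $0$ on all other classes. Then $\chi(\eta)=1$, so it suffices to show that $\chi(\langle\alpha\rangle)=0$ for each reduced $\alpha$.

All the paths $\alpha_J$ are reduced, and their crossings correspond to those of $\alpha$, with the same signs. Suppose that $j-1$ lines separate $\tilde p$ from $\tilde\gamma$. Then $\chi([\alpha_J])=1$ exactly when $\alpha_J$ starts at $p$ and the $j$-th crossing of its lift lies on $\tilde\gamma$. In that case the $j$-th crossing is negative. Whether a turn is inserted at the $j$-th crossing does not affect the line on which this crossing lies. So the sets $J$ with $\chi([\alpha_J])=1$ come in pairs, and $\chi(\langle\alpha\rangle)=0$.
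\end{proof}

\subsection{Augmentations for fillings with compressing disks}

\begin{proposition}\label{prop:divisibility}
After possibly reversing the co-orientation convention of Definition~\ref{def:disk}, once and for all, the following holds. If $\gamma$ bounds a compressing disk for a filling $L$ and is not null-homotopic, then $\epsilon_L$ is homotopic to a morphism with values in $\cU_\gamma$.
\end{proposition}

\begin{proof}
We first examine the fixed annulus $L_H$. Use the resolution \cite{Ng} of the front of $H$, which consists of two overlapping eyes. There are two chords $x$ and $y$ joining the two components in opposite directions. There is also one chord $z_j$ with both ends on the $j$-th component, for $j=1,2$. With suitable capping paths,
\[
\partial z_1=1+t+xy,
\]
where $t$ is the loop around the first component.

Let $e$ be an arc crossing $L_H$ from the first component to the second. Then $\epsilon_{L_H}(x)=X(t)\,e$ and $\epsilon_{L_H}(y)=e^{-1}Y(t)$ for some $X,Y\in\FF[t^{\pm1}]$. The equation $\epsilon_{L_H}\partial z_1=0$ gives $XY=1+t$. Since $1+t$ is prime, it divides $X$ or $Y$. We choose the convention so that the corresponding arc, $e$ or $e^{-1}$, crosses $\gamma_H$ negatively. The terms of $\epsilon_{L_H}(z_j)$ are paths in an annulus with both ends on the same boundary circle, so they can be pushed off $\gamma_H$.

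By Proposition~\ref{prop:hopf}, Remark~\ref{rem:conventions} and Theorem~\ref{thm:EHK}(1), we have $\epsilon_L\simeq\Phi_{L_H}\Phi_E$, where $L=L_H\cup E$ and $\gamma=\gamma_H$. The image of a word in $\cA(H;E)$ under $\Phi_{L_H}$ is a product of paths in $E$, which miss $\gamma$, and of the four elements just described. So it lies in $\cU_\gamma$.
\end{proof}

We use this convention from now on. Reversing all the curves at once does not affect Theorem~\ref{thm:CG}.

\subsection{An obstruction to decomposability}

\begin{definition}[Heavy systems]
A \emph{heavy system} on a filling $L$ consists of
\begin{itemize}
\item a compact subsurface $S$ of the interior of $L$, none of whose boundary components is null-homotopic in $L$, and
\item compressing disks $D_1,\dots,D_r$, with $r\ge1$, whose boundaries $\gamma_i$ lie in the interior of $S$ and are non-zero in $H_1(L;\ZZ)$,
\end{itemize}
such that, for some component $\delta$ of $\partial S$ and some integers $w_i\ge2$,
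\begin{equation}\label{eq:heavy}
\sum_{i=1}^r w_i[\gamma_i]=\pm[\delta]\quad\text{in }H_1(S;\ZZ).
\end{equation}
The disks are allowed to intersect each other.
\end{definition}

\begin{lemma}\label{lem:neutral}
Given a heavy system, a class $\eta\in\pi_L$ which is non-negative for every $\gamma_i$ is neutral for every $\gamma_i$.
\end{lemma}

\begin{proof}
As in Section~\ref{sec:curve}, choose a representative of $\eta$ which is reduced with respect to $\partial S$. Its lift $\tilde\eta$ meets each component $\tilde S$ of the preimage of $S$ in at most one arc $\tilde\sigma$. Let $\sigma$ be the image of this arc, which has its endpoints on $\partial S$. For each lift $\tilde\gamma_i\subset\tilde S$ we have $\tilde\sigma\cdot\tilde\gamma_i=\tilde\eta\cdot\tilde\gamma_i\ge0$, and the sum of these numbers is $\sigma\cdot\gamma_i$.

An arc in $S$ has intersection number $0$ or $\pm1$ with the class of a boundary component. By \eqref{eq:heavy},
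\[
\sum_i w_i\,(\sigma\cdot\gamma_i)\le1 .
\]
Since all $w_i\ge2$, each $\sigma\cdot\gamma_i$ vanishes. Hence so does each $\tilde\eta\cdot\tilde\gamma_i$.
\end{proof}

\begin{theorem}\label{thm:obstruction}
A filling with a heavy system is not decomposable.
\end{theorem}

\begin{proof}
Hamiltonian isotopies preserve heavy systems. So suppose that $L=E_1\cup\dots\cup E_m$ has a heavy system, where each $E_k$ is elementary. Let $\Lambda^k$ be the positive end of $E_k$, let $\Lambda^0=\varnothing$, and put
\[
\cA_k=\cA(\Lambda^k;E_{k+1}\cup\dots\cup E_m),\qquad
f_k=\Phi_{E_1}\cdots\Phi_{E_k}\colon\cA_k\to\FF[\pi_L].
\]
We claim that, for all $k$ and $i$, the morphism $f_k$ is homotopic to a morphism with values in $\cU_{\gamma_i}$. We argue by downward induction on $k$, for all $i$ at once. For $k=m$, we have $f_m\simeq\epsilon_L$, and the claim is Proposition~\ref{prop:divisibility}.

Assume the claim for $k$. If $E_k$ is a trace or a birth, Lemma~\ref{lem:descent}(1) gives the claim for $k-1$. Suppose that $E_k$ is a saddle, with arc $\eta\in\pi_L$. The same lemma shows that $\eta\in\cU_{\gamma_i}$ for every $i$. By Lemma~\ref{lem:paths}(1), the class $\eta$ is non-negative for every $\gamma_i$. By Lemma~\ref{lem:neutral}, it is neutral for every $\gamma_i$. Then $\eta^{-1}$ is neutral as well, so $\eta^{-1}\in\cU_{\gamma_i}$. Now Lemma~\ref{lem:descent}(1) gives the claim for $k-1$.

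The morphism $f_0$ is the identity of $\FF[\pi_L]$, and the differential there is zero. So the claim says that $\cU_{\gamma_1}=\FF[\pi_L]$. But $[\gamma_1]\ne0$, so by Lefschetz duality some class in $\pi_L$ has negative intersection number with $\gamma_1$. This contradicts Lemma~\ref{lem:paths}(1).
\end{proof}

\section{Non-decomposable fillings}\label{sec:fillings}

\subsection{Heavy systems from mutations}
A \emph{weight} for a quiver $Q=(b_{ij})$ is a primitive integer vector $w$ in the kernel of its matrix. The matrix of $\mu_kQ$ represents the same skew-symmetric form in the basis
\[
e_k'=-e_k,\qquad e_i'=e_i+\max(b_{ik},0)\,e_k\quad(i\ne k).
\]
Writing $w$ in this basis, we obtain a weight $w'$ for $\mu_kQ$, where
\begin{equation}\label{eq:weights}
w_k'=\sum_i\max(b_{ik},0)\,w_i-w_k,\qquad w_i'=w_i\quad(i\ne k).
\end{equation}

Define integers $u_n$ by
\[
u_0=u_1=1,\qquad u_2=2,\qquad u_{n+3}=2u_{n+1}u_{n+2}-u_n .
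\]
The sequence begins $1,1,2,3,11,64,1405$, and by induction it is strictly increasing from $u_1$ on.

\begin{lemma}\label{lem:mutations}
For each $n\ge0$, there is a quiver $Q_n$, mutation equivalent to the brick quiver of $\beta_0$, with a weight $w$ which has exactly three non-zero entries, equal to $u_n,u_{n+1},u_{n+2}$. The corresponding vertices form an oriented triangle, in which the side opposite to a vertex $i$ has $2w_i$ arrows.
\end{lemma}

\begin{proof}
Number the letters of $\beta_0$ from $1$ to $9$. Call the $\sigma_1$-bricks $[1,2],[2,3],[3,6],[6,7]$ the vertices $1,2,3,4$. Call the $\sigma_2$-bricks $[4,5],[5,8],[8,9]$ the vertices $s,5,s'$. The brick graph is the tree with edges $12$, $23$, $34$, $35$, $5s$ and $5s'$. All orientations of a tree are related by mutations at sinks and sources, so we may start from
\[
1\to2\to3\to5\to T,\qquad 4\to3 .
\]
Here $T$ stands for each of the two vertices $s$ and $s'$.

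These two vertices are \emph{twins}: they have equal rows in the matrix, and in particular they are not adjacent. They remain twins after a mutation at any other vertex, and after $\mu_T=\mu_s\mu_{s'}$. Note that $\mu_T$ adds two arrows $i\to j$ for each path $i\to T\to j$.

We perform the following mutations in order. At each step we record only the full subquiver on the vertices that are still needed. This is allowed because mutation commutes with restriction to a full subquiver containing the mutated vertex.
\[
\begin{array}{c|l}
\text{mutation}&\text{full subquiver afterwards}\\ \hline
\mu_5&1\to2\to3\to T,\quad 4\to3\\
\mu_3&1\to2\to T\leftarrow4\\
\mu_4&1\to2\to T\to4\\
\mu_T&1\to2\rr4\to T,\quad T\to2\\
\mu_2&1\rr4\leftarrow T\\
\mu_1&T\to4\rr1\\
\mu_4&T\rr1
\end{array}
\]
Since $s$ and $s'$ are still twins, $w=e_s-e_{s'}$ is a weight for the whole quiver.

Next we apply $\mu_{s'}$. This gives $s\rr1\rr s'$ and, by \eqref{eq:weights}, the weight $e_s+e_{s'}$. Then we apply $\mu_1$. This gives an oriented triangle with $s'\rr1\rr s$ and four arrows $s\to s'$, and the weight has entries $(w_s,w_{s'},w_1)=(1,1,2)$. This is $Q_0$.

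Suppose that $Q_n$ has been constructed, and let $i,j,l$ be the vertices of weights $u_n,u_{n+1},u_{n+2}$. Mutation at $i$ replaces $w_i$ by $2w_jw_l-w_i=u_{n+3}$. It reverses the triangle, and the side $jl$ now has $4w_jw_l-2w_i=2u_{n+3}$ arrows. So we may take $Q_{n+1}=\mu_iQ_n$.
\end{proof}

Let $L_n$ be the filling of $\Lambda_0$ given by Theorem~\ref{thm:CG} for the quiver $Q_n$. It is connected, has first Betti number $7$, and has two boundary components. Thus it has genus $3$, and the radical of its intersection form is generated by a boundary component $\delta$. A weight is a primitive element of this radical. So three of the compressing disks have boundaries $\gamma_1,\gamma_2,\gamma_3$ with
\begin{equation}\label{eq:relation}
\sum_{i=1}^3w_i[\gamma_i]=\pm[\delta]\ \text{ in }H_1(L_n;\ZZ),\qquad (w_1,w_2,w_3)=(u_n,u_{n+1},u_{n+2}).
\end{equation}

\begin{proposition}\label{prop:nondec}
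Let $n\ge2$, and let $C$ be a cobordism from $\Lambda_0$ all of whose components reach the positive end. Then $L_n\cup C$ is not decomposable.
\end{proposition}

\begin{proof}
We attach $C$ outside a ball containing the three disks. By the assumption on $C$, we have $H_2(C,\Lambda_0)=0$, so $H_1(L_n)\to H_1(L_n\cup C)$ is injective. Hence the curves $\gamma_i$ and both boundary components of $L_n$ are homologically non-trivial in $L_n\cup C$. By \eqref{eq:relation}, the subsurface $S=L_n$ and the three disks form a heavy system, and Theorem~\ref{thm:obstruction} applies.
\end{proof}

\subsection{Distinguishing the fillings}
We compute $\cA(\Lambda_0)$ from the resolution of the rainbow front. Its chords are the crossings of $\beta_0$, which are cycles, and one chord for each right cusp. Call a chord \emph{mixed} if it joins different components. Every mixed chord is a crossing.

For a mixed chord $a$, capped off by paths in $\Lambda_0$, let $\bar\epsilon_n(a)\in\FF[H_1(L_n,P)]$ be the image of $\epsilon_{L_n}(a)$. The difference of two of its terms is a class in $H_1(L_n)$. Let $I_n$ be the maximum of $|\zeta\cdot\zeta'|$ over all mixed chords $a$ and all such differences $\zeta,\zeta'$ for $\bar\epsilon_n(a)$.

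\begin{lemma}\label{lem:growth}
For $n\ge3$, we have $I_n\ge2u_n$.
\end{lemma}

\begin{proof}
First, $\bar\epsilon_n(a)\ne0$ for some mixed chord $a$. Otherwise $\bar\epsilon_n$ would restrict to a $\ZZ/2\ZZ$-graded augmentation of one component of $\Lambda_0$, with values in the fraction field of $\FF[H_1(L_n)]$. By Leverson's theorem \cite{Lev}, a $\ZZ/2\ZZ$-graded augmentation of a knot to a field sends the loop around the knot to $-1$, which here equals $1$. But this loop is sent to $[\delta]^{\pm1}\ne1$.

Fix such a chord $a$. It is a cycle, so $\epsilon_{L_n}(a)\in\cU_{\gamma_i}$ for $i=1,2,3$ by Proposition~\ref{prop:divisibility}. Every term $\xi$ of $\bar\epsilon_n(a)$ joins the two boundary components, so by \eqref{eq:relation},
\begin{equation}\label{eq:degree}
\sum_iw_i\,(\xi\cdot\gamma_i)=\pm1 .
\end{equation}
Call an index $i$ \emph{active} if some term has $\xi\cdot\gamma_i=-m<0$. In that case, by Lemma~\ref{lem:paths}(2), there are two terms $\xi$ and $\xi'=\xi+k[\gamma_i]$ with $\xi\cdot\gamma_i=-m$ and $k\ge m$. Since all $w_i\ge2$, equation \eqref{eq:degree} shows that some index is active.

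Suppose that only one index $i$ is active. By Lemma~\ref{lem:mutations}, we may name the other two $j$ and $l$ so that $\gamma_i\cdot\gamma_j=2w_l$. Then $\xi\cdot\gamma_j\ge0$ gives $\xi'\cdot\gamma_j\ge2mw_l$, and we also have $\xi'\cdot\gamma_l\ge0$. So \eqref{eq:degree} for $\xi'$ gives
\[
1\ge m(2w_jw_l-w_i)\ge 2u_nu_{n+1}-u_{n+2}=u_{n-1}\ge2,
\]
which is absurd.

Hence two indices $i\ne j$ are active. Non-zero multiples of $[\gamma_i]$ and of $[\gamma_j]$ are then differences of terms, and $I_n\ge|\gamma_i\cdot\gamma_j|\ge2u_n$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $C$ be a decomposable cobordism from $\Lambda_0$ to $\Lambda$, possibly trivial. The fillings $L_n\cup C$ of $\Lambda$, for $n\ge2$, are not decomposable and represent infinitely many isotopy classes.
\end{theorem}

\begin{proof}
They are not decomposable by Proposition~\ref{prop:nondec}. Suppose that $L_n\cup C$ is isotopic to $L_m\cup C$. The isotopy gives a diffeomorphism $\varphi$ between them which fixes $\Lambda$. By Theorem~\ref{thm:EHK}(1),
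\[
\varphi_*\Phi_{L_n}\Phi_C\simeq\Phi_{L_m}\Phi_C .
\]
Applying Lemma~\ref{lem:descent}(2) to the pieces of $C$ from top to bottom, we get $\varphi_*\Phi_{L_n}\simeq\Phi_{L_m}$ on $\cA(\Lambda_0;C)$. So the two morphisms agree on each mixed chord of $\Lambda_0$, capped off by paths in $C$.

The maps $H_1(L_n)\to H_1(L_n\cup C)$ and $H_1(L_m)\to H_1(L_m\cup C)$ are injective. They preserve intersection numbers, and so does $\varphi_*$. Therefore $I_n=I_m$. By Lemma~\ref{lem:growth}, the numbers $I_n$ are unbounded, so there are infinitely many isotopy classes.
\end{proof}

\subsection{Torus links and algebraic links}

\begin{lemma}\label{lem:minors}
Suppose that one of the words $(\sigma_1\sigma_2)^6\sigma_i$ with $i\le2$, or $(\sigma_1\sigma_2\sigma_3)^4\sigma_i$ with $i\le3$, is obtained from a positive braid word $\beta$ by deleting letters. Then there is a decomposable cobordism from $\Lambda_0$ to $\Lambda_\beta$.
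\end{lemma}

\begin{proof}
We use the moves recalled in Section~\ref{sec:braids}. After the deletions, any unused strands close up to split unknots, which are filled by births. So we may assume that $\beta$ is one of the listed words.

For $\tau=\sigma_1\cdots\sigma_{m-1}$ and $i\le m-2$, we have $\tau\sigma_i=\sigma_{i+1}\tau$. Thus $\tau^k\sigma_i$ and $\tau^k\sigma_{i+1}$ are related by braid relations and cyclic rotation, and we may assume that $i=1$. We write $j$ for $\sigma_j$.

The word $(12)^61$ contains
\[
(1)(12)(2)(1)(12)(2)\,1=112211221,
\]
which is a rotation of $\beta_0$. The word $(123)^41$ contains $(123)(23)(12)(23)\,1$, and the braid relations give
\[
1232312231=1223212231=1223112131=1221132311=1221123211 .
\]
The last word contains $\sigma_3$ only once. It destabilizes to $122112211$, which is again a rotation of $\beta_0$.
\end{proof}

For an isolated plane curve singularity of multiplicity $m$, a generic linear projection presents the link as the closure of a positive braid on $m$ strands. The \emph{Legendrian link of the singularity} is the rainbow closure of this braid. Recall that $X_9$ and $J_{10}$ are the topological types of $x^4+y^4$ and $x^6+y^3$.

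\begin{corollary}\label{cor:singularities}
The following links have infinitely many pairwise non-isotopic, non-decomposable fillings:
\begin{enumerate}
\item the $(p,q)$ torus link, for $p,q\ge3$ with $(p-2)(q-2)>4$;
\item the Legendrian link of an isolated plane curve singularity not of type $ADE$, $X_9$ or $J_{10}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to check the hypothesis of Lemma~\ref{lem:minors}.

For (1), we may assume $p\le q$. Then either $p=3$ and $q\ge7$, or $p\ge4$ and $q\ge5$. In both cases $(\sigma_1\cdots\sigma_{p-1})^q$ contains one of the required words.

For (2), we have $m\ge3$, since double points have type $A$. Project to the $x$-axis and blow up by $y=xy'$. This writes the braid as $(\sigma_1\cdots\sigma_{m-1})^m\beta'$, where $\beta'$ is the positive braid of the strict transform. There are three cases.
\begin{itemize}
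\item If $m\ge5$, the first factor already contains $(\sigma_1\sigma_2\sigma_3)^4\sigma_1$.
\item If $m=4$, the word $\beta'$ is non-empty unless the singularity is an ordinary quadruple point, which is $X_9$.
\item If $m=3$, the singularity has type $D$ or $E$ unless its strict transform has a triple point \cite[Section~II.8]{BHPV}. In the latter case, a second blow-up writes the braid as $(\sigma_1\sigma_2)^6\beta''$ with $\beta''$ positive. The word $\beta''$ is empty only for $J_{10}$.\qedhere
\end{itemize}
\end{proof}

Theorem~\ref{thm:main}, Corollary~\ref{cor:singularities} and Proposition~\ref{prop:nondec} together prove the Main Theorem.

\end{document}
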